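\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\wsat}{\mathrm{wsat}}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\ta}{\mathtt a}
\newcommand{\tb}{\mathtt b}

\title{Weakly Saturated Hypergraphs and the Error Term\\ in Tuza's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weak saturation number $\wsat(n,H)$ of an $r$-uniform hypergraph $H$ is the least number of edges on $n$ vertices from which all other edges can be added one at a time, each completing a new copy of $H$. Shapira and Tyomkyn proved that $\wsat(n,H)=C_Hn^{s-1}+o(n^{s-1})$, where $s$ is the sparseness of $H$. Tuza conjectured in 1992 that the error term is $O(n^{s-2})$. We disprove this conjecture for all $r\ge s\ge2$, and in particular for graphs. In fact, the error term $o(n^{s-1})$ cannot be improved by any computable factor, and the constant $C_H$ can be transcendental, or even uncomputable.
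\end{abstract}

\section{Introduction}\label{sec:intro}

Once a normalized extremal function is known to converge, two questions remain: how fast does it converge, and what can the limit be? For the Tur\'an number of a graph both have pleasant answers, since the limit is rational and the convergence is polynomially fast. We show here that weak saturation numbers behave very differently, already for graphs.

Let $H$ be an $r$-uniform hypergraph, or \emph{$r$-graph}. An $r$-graph $G$ on $n$ vertices is \emph{weakly $H$-saturated} if its non-edges can be added in some order so that each lies in a copy of $H$ at the moment it is added. The least number of edges of such a $G$ is denoted by $\wsat(n,H)$. This function was introduced by Bollob\'as~\cite{Bol} and determined for cliques by Frankl~\cite{Fra} and Kalai~\cite{Kal}. Its order of magnitude is governed by the \emph{sparseness} $s=s(H)$, the least size of a vertex set that lies in exactly one edge of $H$. Indeed, Tuza~\cite{Tuza} proved that $\wsat(n,H)=\Theta(n^{s-1})$, and he conjectured that
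\begin{equation}\label{eq:tuza}
\wsat(n,H)=C_Hn^{s-1}+O(n^{s-2})
\end{equation}
for some constant $C_H$. The weaker statement
\begin{equation}\label{eq:ST}
\wsat(n,H)=C_Hn^{s-1}+o(n^{s-1})
\end{equation}
is due to Alon~\cite{Alon} for graphs and to Shapira and Tyomkyn~\cite{ST} in general.

Terekhov~\cite{Ter} later found a short proof of \eqref{eq:ST}. His argument shows that $(s-1)!\,C_H$ is the infimum over $n$ of $\wsat(n,H)/\binom{n-|V(H)|}{s-1}$, so the lower bound in \eqref{eq:tuza} always holds. The upper bound has remained open even for graphs, where it is known in special cases. Terekhov and Zhukovskii~\cite{TZ} observed that it holds when $C_H=\delta(H)-1$, and Ascoli and He~\cite{AH} proved it when $C_H<\delta(H)/2$. Ascoli and He also determined all rational values of $C_H$ for graphs, leaving open whether there are any others.

Our main result says that \eqref{eq:ST} is best possible. Recall that a real number is \emph{computable} if some algorithm approximates it to any requested precision.

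\begin{theorem}\label{thm:main}
For all $r\ge s\ge2$ there is a connected $r$-graph $H$ of sparseness $s$ such that $C_H$ is not computable, and such that for every computable, non-decreasing and unbounded $\omega:\mathbb N\to\mathbb N$ and all $n\ge n_0(\omega)$,
$$
\wsat(n,H)\ge C_Hn^{s-1}+\frac{n^{s-1}}{\omega(n)}.
$$
\end{theorem}

For example, there is a graph $H$ for which $\wsat(n,H)-C_Hn$ eventually exceeds $n/\log^*n$. The assumption that $\omega$ is computable cannot be dropped. There are only countably many hypergraphs, so by \eqref{eq:ST} and diagonalization some $\omega(n)\to\infty$ makes the error $O_H(n^{s-1}/\omega(n))$ for all of them.

The proof of Theorem~\ref{thm:main} uses one deep result as a black box, namely the undecidability theorem behind the disproof of the Aldous--Lyons conjecture by Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}. This input is not needed in order to refute \eqref{eq:tuza}, and we prove the following without it.

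\begin{theorem}\label{thm:elem}
For all $r\ge s\ge2$ there are a connected $r$-graph $H$ of sparseness $s$ and a constant $a$ such that $C_H$ is transcendental and, for all large $n$,
$$
\wsat(n,H)\ge C_Hn^{s-1}+\frac{n^{s-1}}{(\log n)^a}.
$$
\end{theorem}

We do not determine the set of all limits. By the formula above, $C_H$ is the infimum of a computable sequence of rationals, and it would be interesting to know whether every such number that is at least $3/2$ arises from a graph. For undecidability in hypergraph Tur\'an problems see Li and Liu~\cite{LL}.

\paragraph{Proof and paper overview:}
We first show that weak saturation can simulate, exactly, any problem of minimizing a local cost over finite sets equipped with permutations. Elements are represented by rigid near-cliques and permutations by complete bipartite graphs between them. An element earns free edges when its neighbourhood has low cost. The difficulty is that a part of the hypergraph which has already been completed can imitate any configuration, and we must show that exploiting this never pays. As in~\cite{TZ,AH} we follow the order in which the process first uses each part of the hypergraph, and as in~\cite{AH} we let one $H$ stand for a finite family.

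We then build a single local cost that runs infinitely many tests at once, each on a small fixed proportion of the elements. The reward for a test is available only on very large sets, which forces slow convergence. Encoding a real number by a hierarchy of geometrically decreasing densities is in the spirit of Hochman and Meyerovitch~\cite{HM}.

Section~\ref{sec:prelim} states the simulation theorem and collects some tools. That theorem is proved in Section~\ref{sec:transfer}, and Theorems~\ref{thm:main} and~\ref{thm:elem} are proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

A \emph{$k$-system} is a finite non-empty set $X$ with permutations $\sigma_1,\dots,\sigma_k$. We call the $\sigma_i^{\pm1}$ \emph{letters}, and write $xw$ for the image of $x\in X$ under a word $w$, read from left to right. We also view $X$ as a digraph with an arrow of colour $i$ from $x$ to $x\sigma_i$; distances ignore directions.

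A \emph{local cost} is a function $f(X,x)\in\{0,\dots,m\}$ that depends only on which words of length at most $R$ fix $x$. Here $k,m,R$ are fixed positive integers. Put
$$
f(X)=\sum_{x\in X}f(X,x),\qquad \mu_f(N)=\min_{|X|\le N}\frac{f(X)}{|X|},\qquad \mu_f=\inf_N\mu_f(N).
$$

\begin{theorem}\label{thm:transfer}
For all $r\ge s\ge2$ and every local cost $f$ there are a connected $r$-graph $H$ of sparseness $s$ and positive integers $A,q$ such that
$$
C_H=\frac{A+\mu_f}{q\,(s-1)!}\qquad\text{and}\qquad
\wsat(n,H)\ge\frac{A+\mu_f(n^{s-1})}{q}\binom n{s-1}\quad\text{for all large }n.
$$
\end{theorem}

The proof uses two simple lemmas. The first replaces a saturation process by a sequence of steps, in each of which we pay for all new edges but one.

\begin{lemma}\label{lem:price}
Suppose that every edge of $H$ lies in a subgraph of $H$ isomorphic to a member of a family $\mathcal P$, and let $n\ge|V(H)|$. Then $K_n^r$ is the union of copies $P_1,P_2,\dots$ of members of $\mathcal P$ such that the edge sets $E_t=P_t\setminus(P_1\cup\dots\cup P_{t-1})$ are non-empty and $\sum_t(|E_t|-1)\le\wsat(n,H)$.
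\end{lemma}
\begin{proof}
Let $G$ be a smallest weakly $H$-saturated $r$-graph, with non-edges added in the order $e_1,e_2,\dots$. Choose a copy $P_t\subseteq G\cup\{e_1,\dots,e_t\}$ containing $e_t$. Then $e_t\in E_t$ and $E_t\setminus\{e_t\}\subseteq G$. All edges still uncovered at the end belong to $G$, and we cover them greedily by further copies. The bound follows because the sets $E_t$ are disjoint.
\end{proof}

\begin{lemma}\label{lem:rigid}
For every $\ell\ge2$ there is an integer $\gamma$ such that for all large $q$ some $q$-vertex graph $Q$ with exactly $\gamma$ non-edges has an independent set $I$ of size $\ell$ with the following property. Every permutation of $V(Q)$ either is an automorphism fixing $I$ pointwise, or maps at least $\ell-1$ edges to non-edges.
\end{lemma}
\begin{proof}
Take disjoint sets $V_1,\dots,V_\ell$ with $|V_i|=\ell^2+\ell+i$, and let $I=\{v_1,\dots,v_\ell\}$ with $v_i\in V_i$. Let $J$ be the union of the cliques on $I,V_1,\dots,V_\ell$, padded with isolated vertices, and let $Q$ be its complement. Call the sets $V_i$ and the remaining singletons \emph{parts}.

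Suppose that $\pi$ maps fewer than $\ell-1$ edges of $Q$ out of $Q$. Equivalently, it maps fewer than $\ell-1$ edges of $J$ out of $J$. If $\pi(V_i)$ met two parts, it would contain at least $|V_i|-1$ pairs joining different parts, at most $\binom\ell2$ of them in $J$, a contradiction. So each $V_i$ is mapped into a part, and by comparing sizes, onto itself. If $\pi(v_i)\ne v_i$, then all $\ell-1$ edges $v_iv_j$ are mapped out of $J$. Hence $\pi$ fixes $I$ pointwise and is an automorphism.
\end{proof}

When constructing local costs it is convenient to let each element carry a \emph{label} from a finite set, and to let $f(X,x)$ depend also on the labels of the elements $xw$ with $|w|\le R$. This gives nothing new.

\begin{lemma}\label{lem:labels}
For every local cost $f$ on labelled systems there is a local cost $f'$ on unlabelled systems with $\mu_{f'}=\mu_f$ and $\mu_{f'}(N)\ge\mu_f(N)$ for all $N$.
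\end{lemma}
\begin{proof}
Fix a surjection from $\{0,1\}^t$ onto the labels, add $t$ permutations, and read the label of an element from which of them fix it. This turns an unlabelled system into a labelled one and so defines $f'$. Conversely, two disjoint copies of any labelled system arise in this way: each new permutation fixes or swaps the two copies of each element.
\end{proof}

Finally, we need the usual fact that a computation can be checked locally. A \emph{rule} is a condition on $x$ that depends only on a bounded neighbourhood of $x$ in a labelled system. Suppose that each label includes a \emph{symbol}, which is either blank or taken from a finite alphabet. Certain symbols are \emph{root symbols}, and elements carrying them are \emph{roots}. Given a permutation $\nu$, the \emph{strip} of a root $x$ is the sequence $x,x\nu,x\nu^2,\dots$, stopped just before the next root. Distinct strips are disjoint. The \emph{text} of a strip is the string of its symbols before the first blank.

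\begin{lemma}\label{lem:strip}
Let $\LL$ be a set of strings, each having a root symbol in its first position and nowhere else. Suppose that a one-tape Turing machine accepts exactly $\LL$, taking at most $t(u)\ge|u|$ steps on $u\in\LL$. Then there is a rule, for labelled systems with two permutations $\nu,\delta$, with the following properties.
\begin{itemize}
\item[(i)] If all elements of a strip obey the rule, then its text is in $\LL$.
\item[(ii)] For each $u\in\LL$ there is a system with $O(t(u)^2)$ elements, all obeying the rule, that consists of one strip with text $u$ and has only blanks outside the text.
\item[(iii)] Elements with a special blank label, called \emph{fillers}, always obey the rule.
\end{itemize}
\end{lemma}
\begin{proof}
We forbid a filler from following a non-filler along $\nu$. The other labels mark the beginnings of \emph{rows}, and every root begins a row. They also record whether the current row is the first in its strip, and its direction, which alternates. These data are checked along $\nu$. For $x$ outside the first row we require that $x\delta=x\nu^{-1}$ if $x$ begins a row, that $x\delta=x\nu^{-1}\delta\nu^{-1}$ otherwise, and that $x\nu$ begins a row if and only if $x\delta$ does. By induction, in a strip obeying these conditions $\delta$ maps each row onto the previous one in reverse order. So the strip is a rectangle traversed in zigzag, and $\delta$ points one row up.

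We may assume that the machine never moves left of its initial square, and that it accepts on that square and then idles. Let each label also hold a tape square, possibly with the head and its state. We impose the standard local conditions saying that the first row is the initial configuration with the whole text as input, that each row follows from the previous one, that the head stays inside the rectangle, and that the last element of the strip holds the accepting state. This gives (i). For (ii) write down the accepting computation with an even number of rows, close $\nu$ to a cycle, and extend $\delta$ to a permutation.
\end{proof}

\section{Proof of Theorem~\ref{thm:transfer}}\label{sec:transfer}

Fix $r,s$ and $f$, with parameters $k,m,R$, and put
$$
b=(2k+1)^R,\qquad M=2mb+3,\qquad \Lambda=kM^2+M+mb,\qquad L=(2k+\Lambda)M^2+M+2m.
$$
Apply Lemma~\ref{lem:rigid} with $\ell=L+(b+1)\Lambda+1$, taking $q$ large in terms of all these constants and $\gamma$. Then take $D$ large in terms of $q$ and $r$. Set
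$$
A=e(Q)+M-1+k(M^2-1),\qquad\text{so that}\qquad A+m\le e(Q)+\Lambda.
$$
Inside $I$ we reserve the following disjoint sets: an \emph{out-port} and an \emph{in-port} for each colour $i\in[k]$, and an \emph{anchor}, all of size $M$; and $m$ \emph{flags}, numbered $1,\dots,m$, each consisting of a first and a second pair of vertices.

\paragraph{The hypergraph $H$.}
Let $Y$ be a subdigraph of a $k$-system. The graph $P(Y)$ consists of disjoint copies $Q_y$ of $Q$, for $y\in Y$, together with a \emph{link} for each arrow. For an arrow of colour $i$ from $y$ to $y'$, possibly a loop, the link is the complete bipartite graph between out-port $i$ of $Q_y$ and in-port $i$ of $Q_{y'}$. A \emph{ball} is a rooted digraph $(Y,y)$ induced in some $k$-system by the elements within distance $R$ of $y$. A ball has at most $b$ elements and determines a value $f(Y,y)$.

Let $P$ be a graph $P(Y)$, possibly with some pairs of flags added as edges. Take new disjoint sets $T,Z,K$ of sizes $s-2$, $r-s$ and $D+r$, and a vertex $o\in K$. We call $(s-1)$-sets of vertices \emph{points}. The \emph{core points} are the sets $T\cup\{u\}$ with $u\in V(P)$, and all other points are \emph{padding points}. The $r$-graph $\widehat P$ on $V(P)\cup T\cup Z\cup K$ has as its edges
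\begin{itemize}
\item the sets $T\cup Z\cup e$, where $e$ is an edge of $P$;
\item the sets $T\cup Z\cup\{u,o\}$, where $u$ is in the anchor of some $Q_y$ (the \emph{star} of $Q_y$);
\item all $r$-sets containing no core point.
\end{itemize}
We keep the words link and flag for the corresponding sets of $r$-edges. For $r=s=2$ the points are just the vertices, and $\widehat P$ is $P$ attached by stars to a clique on $K$.

The \emph{patterns} are the following $r$-graphs, finitely many up to isomorphism.
\begin{itemize}
\item[(P1)] $\widehat Q$.
\item[(P2)] $\widehat{P(Y)}$, where $Y$ is a single arrow or loop.
\item[(P3)] $\widehat P$, where $P$ is $Q$ with both pairs of one flag.
\item[(P4)] $\widehat P$, where $(Y,y)$ is a ball, $f(Y,y)<h\le m$, and $P$ is $P(Y)$ with the first pair of flag $h$ of $Q_y$.
\item[(P5)] $\widehat P$ with one more edge $T\cup\{u\}\cup W$. Here $(Y,y)$ is a ball, $P$ is $P(Y)$ with both pairs of every flag of every copy of $Q$, $u\in V(Q_y)$, and $W\subseteq K\setminus\{o\}$ has size $r-s+1$.
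\item[(P6)] The template of~\cite{ST}: for an $r$-set $e_0$ disjoint from $K$ and an $s$-set $S\subseteq e_0$, the $r$-graph on $e_0\cup K$ whose edges are $e_0$ and all $r$-sets not containing $S$.
\end{itemize}
In (P4) and (P5) we call $Q_y$ the \emph{centre}. Let $H$ be the disjoint union of these patterns, together with the complete $r$-graph on the union of their sets $K$. We regard this complete $r$-graph as one more pattern, (P7). In (P6) and (P7) all points count as padding points.

In every pattern each padding point lies in at least $D$ edges, obtained by adding vertices of $K$, and each core point lies in at least two. The set $S$ lies in exactly one edge of $H$. Hence $s(H)=s$, and $H$ is clearly connected.

\begin{lemma}\label{lem:upper}
For every $k$-system $X$ we have $\wsat(n,H)\le\frac1q\bigl(A+\frac{f(X)}{|X|}\bigr)\binom n{s-1}+O_X(n^{s-2})$.
\end{lemma}
\begin{proof}
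Let $B$ consist of the first $2|V(H)|$ vertices of $[n]$, and put into $G$ the $O(n^{s-2})$ edges having at most $s-2$ vertices outside $B$. A copy of one of (P1)--(P6) with $K\subseteq B$ then extends to a copy of $H$, by placing all other vertices in $B$. So we may add any edge that completes such a copy. Fix an $(r-s)$-set $Z\subseteq B$ and a vertex $o\in B\setminus Z$, and let $B'=B\setminus(Z\cup\{o\})$.

For an $(s-2)$-set $T\subseteq[n]\setminus B$ let $U_T$ be the set of vertices smaller than all elements of $T$; if $s=2$ then $U_T=[n]$. We treat the sets $T$ in order of increasing sum. At stage $T$ we obtain all edges $T\cup W$ with $W\subseteq U_T$. Every edge is either in $G$ already or belongs to the stage of its $s-2$ largest vertices. In particular, when stage $T$ begins, all $r$-subsets of $T\cup U_T$ not containing $T$ are present. Therefore, in a copy of $\widehat P$ with this $T$, with $V(P)\subseteq U_T\setminus B$ and with $Z,K\subseteq B$, all edges containing no core point are present.

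Cover all but fewer than $q|X|$ vertices of $U_T\setminus B$ by disjoint copies of $P(X)$. For each uncovered $u$ put into $G$ all edges $T\cup\{u\}\cup W$ with $W\subseteq B'$. For each copy of $P(X)$, using $T$, $Z$ and $o$, put into $G$ the following $A|X|+f(X)$ edges:
\begin{itemize}
\item for each $x\in X$, all edges of $Q_x$ and its star, except one;
\item all edges of each link, except one;
\item the first edge of flag $h$ of $Q_x$, for each $h\le f(X,x)$.
\end{itemize}
Now (P1) and (P2) supply the omitted edges, (P4) supplies the first edges of the other flags, and (P3) supplies all second edges. Then (P5) supplies all edges $T\cup\{u\}\cup W$ with $u$ covered and $W\subseteq B'$.

We now have every edge $e=T\cup W$ of this stage with $|W\setminus B'|\le1$. The others are added by induction on $|W\setminus B'|$, as in~\cite{Tuza,ST}. Choose an $s$-set $S$ with $T\subseteq S\subseteq T\cup(W\setminus B')$, and a set $K\subseteq B'\setminus e$ of size $D+r$. An $r$-subset of $e\cup K$ not containing $S$ either does not contain $T$, or is present by induction. So $e$ completes a copy of (P6).

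Since $\sum_T|U_T\setminus B|\le\binom n{s-1}$ and there are $O(n^{s-2})$ stages, $G$ has the required size.
\end{proof}

\paragraph{Following an arbitrary process.}
For the lower bound let $n$ be large, and let $P_1,P_2,\dots$ be the copies of patterns given by Lemma~\ref{lem:price}. \emph{Step} $t$ adds the \emph{new} edges $E_t$ at the \emph{price} $|E_t|-1$.

Each copy of $Q$ in the pattern of a step determines a \emph{block}. This is a triple $(T,Z,\varphi)$, where $\varphi$ is the embedding of $V(Q)$ into $[n]$, taken up to automorphisms of $Q$. A block has $q$ points $T\cup\{\varphi(u)\}$ and $e(Q)$ \emph{own} edges $T\cup Z\cup\varphi(e)$. Its ports, anchor and flags are well defined by Lemma~\ref{lem:rigid}.

At any time each point of $[n]$ is \emph{fresh}, \emph{live} or \emph{dead}. All points start fresh, and the live points will be partitioned into blocks that we call \emph{cells}. A block of a step is \emph{regular} if, when the step begins, all its points are fresh, or all are dead, or the block is a live cell. A step is \emph{tame} if all its blocks are regular and all its padding points are dead. Otherwise it is \emph{wild}.

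In a wild step we kill all points of $P_t$, and all points of every live cell that has a point in $P_t$. In a tame step each fresh block is \emph{born} as a live cell. The new edges of a tame step that lie in one of the following sets, if there are any, form an \emph{item}:
\begin{itemize}
\item[(a)] the own edges and the star of a block that is not dead;
\item[(b)] a link with an end in a block that is not dead;
\item[(c)] a flag of a block that is not dead.
\end{itemize}
An item \emph{involves} the one or two cells on which it lies. An item of type (b) \emph{opens} a port of a cell if it is the first item at that port, and it is \emph{proper} if it opens two ports. The \emph{improper} items are the other items of type (b), and the items of type (a) that are not births. At the end of a tame step we kill every cell that has so far been involved in at least $\Lambda$ improper items. If the pattern is (P5) and its centre is a cell, we also kill that cell and say that it \emph{exits}.

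A fresh point lies in no edge added so far. An edge added so far that contains a point of a live cell $C$, but is not one of its own edges, is an \emph{extra} edge of $C$. It was added in a tame step having $C$ as a block, so it lies in a star, link or flag of $C$. This has two consequences.

First, when a step begins, a live cell has at most $L$ extra edges. They come from its first star, its flags, at most $2k$ proper items and fewer than $\Lambda$ improper items. So a live point lies in at most $q+L$ edges, and at the end all points are dead.

Second, let $\Pi$ be a port or the anchor of a live cell $(T,Z,\varphi)$, and let $v$ be a vertex. If one of the sets $T\cup Z\cup\{\varphi(u),v\}$ with $u\in\Pi$ is an extra edge, then all $M$ of them are. Hence every improper item has at least $M$ edges. Moreover, an item that opens a port has $M^2$ edges.

\begin{lemma}\label{lem:wild}
A wild step that kills $F$ fresh points and $G$ cells has price at least
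\begin{equation}\label{eq:wild}
F\cdot\frac{e(Q)+\Lambda}{q}+G\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
Suppose first that $p\ge1$ padding points are not dead. Each lies in at least $D-q-L$ new edges, so there are at least $p(D-q-L)/2^r$ new edges. There are at most $bq$ core points, so \eqref{eq:wild} is at most $(p+bq)(q+\Lambda)$. The claim follows since $D$ is large.

Now suppose that all padding points are dead, so that some block is irregular. Define the \emph{demand} of a block to be $(e(Q)+\Lambda)/q$ for each of its fresh points, plus $\Lambda$ for each live cell it meets. The demands add up to at least \eqref{eq:wild}. The number of new own edges of a regular block is at least its demand minus $\Lambda$. As there are at most $b$ blocks, it suffices to show that for an irregular block this number is at least its demand plus $b\Lambda$.

Suppose that the irregular block has the same points as a live cell $C$. Then its demand is $\Lambda$, and it has the same $T$ and the same image of $\varphi$ as $C$. If the two sets $Z$ differ, then none of its own edges is an own edge of $C$. If they agree, then by Lemma~\ref{lem:rigid} at least $\ell-1$ of them are not. In both cases at least $\ell-1-L=(b+1)\Lambda$ are new, as required.

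Otherwise, split $V(Q)$ into classes according to the corresponding points: the set $V_0$ of fresh ones, the dead ones, and one class for each live cell. At least two classes are non-empty. Let $c\ge1$ be the number of non-empty classes other than the dead one. The demand is at most $|V_0|e(Q)/q+c\Lambda$.

At least $q-1-\gamma$ edges of $Q$ leave each non-empty class. All edges meeting $V_0$ are new. An edge leaving the class of a cell $C$ contains only one point of $C$, because all padding points are dead. So it is not an own edge of $C$, and all but $L$ such edges are new. Thus at least $c(q-1-\gamma-L)/2$ new edges join different classes. Counting each of these with weight $1/2$, we see that the number of new own edges is at least
$$
\frac12\sum_{u\in V_0}\deg_Q(u)+\frac c4(q-1-\gamma-L)\ \ge\ \frac{|V_0|e(Q)}q-\gamma+\frac c4(q-1-\gamma-L).
$$
As $q$ is large, this exceeds the demand by at least $b\Lambda$.
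\end{proof}

Call a cell \emph{defective} if it is ever involved in an improper item or is killed in a wild step. Any other cell exits. The centre of (P5) has links at all its ports, so every port of a non-defective cell is opened by a proper item and lies in no other item.

Let $X$ be the set of all cells ever born. The proper items define $k$ partial injections on $X$, which we extend arbitrarily to permutations. All added arrows join defective cells. Call $x\in X$ \emph{safe} if no defective cell lies within distance $R$ of it.

\begin{lemma}\label{lem:safe}
If $x$ is safe and $1\le h\le f(X,x)$, then the two edges of flag $h$ of $x$ form an item.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the set of cells within distance $R$ of $x$. Let $t$ be the first step in which a cell $z\in\mathcal B$ is killed.

Consider a tame step, no later than $t$, in which $x'\in\mathcal B$ is a block. Suppose that its pattern has a link at the port of $x'$ corresponding to a letter $g$, and that $x'g\in\mathcal B$. We claim that the block at the other end of the link is $x'g$. Indeed, this port lies in only one item, so the link is that proper item. The other block therefore shares points with $x'g$. That cell is not dead when the step begins, so by regularity the block equals $x'g$.

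As $z$ is not defective, it exits in step $t$. A shortest path from $z$ to $x$ stays in $\mathcal B$ and has length at most $R$. By the claim, $x$ is a block of step $t$, so all its flags are present after that step.

Now take the first step that adds an edge of flag $h$ of $x$. It is no later than $t$, so it is tame and has $x$ as a block. If it adds only one of the two edges, its pattern is (P4) with centre $x$, for a ball $(Y,y)$ with $f(Y,y)<h$. By the claim, the block of $Q_{yw}$ is the cell $xw$ whenever $|w|\le R$. Distinct blocks are distinct cells, so the same words of length at most $R$ fix $x$ and $y$. Hence $f(X,x)=f(Y,y)<h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We distribute the prices of the steps. By Lemma~\ref{lem:wild}, a wild step can give $(e(Q)+\Lambda)/q$ to each fresh point and $\Lambda$ to each cell that it kills. In a tame step the items are disjoint, so each item can spend its size minus one. It does so as follows.
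\begin{itemize}
\item A birth gives $e(Q)+M-1$ to its cell.
\item An item gives $(M^2-1)/2$ for each port it opens to the cell of that port.
\item After this an improper item still has at least $M-1=2(mb+1)$, and it gives $mb+1$ to each cell it involves.
\item A flag item with two edges gives $1$ to its cell.
\end{itemize}
Leave the flags aside for a moment. A cell that exits has all $2k$ ports opened. So it receives at least $A$, and at least $A+mb$ if it is defective. Any other cell is defective. It is killed in a wild step or after $\Lambda$ improper items, so it receives at least $e(Q)+M-1+\Lambda\ge A+mb$.

If there are $d$ defective cells, then at most $bd$ cells are unsafe. By Lemma~\ref{lem:safe} the flags therefore contribute at least $f(X)-mbd$. Let $F$ be the number of points killed while fresh, so that $q|X|+F=\binom n{s-1}$. Since $|X|\le n^{s-1}$ and $\mu_f(n^{s-1})\le m$, we obtain
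$$
\wsat(n,H)\ \ge\ A|X|+f(X)+F\cdot\frac{A+m}q\ \ge\ \frac{A+\mu_f(n^{s-1})}q\binom n{s-1},
$$
where $f(X)=0$ if there are no cells. Together with Lemma~\ref{lem:upper} this also gives the value of $C_H$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:elem}}\label{sec:main}

By Theorem~\ref{thm:transfer}, it remains to find local costs for which $\mu_f(N)$ converges slowly. A \emph{test} $\T$ on $k$-systems consists of non-empty words $w_1,\dots,w_p$ and a Boolean circuit. An element $x$ \emph{passes} if the circuit accepts the answers to the questions ``is $xw_t=x$?'', and \emph{fails} otherwise. Put $|\T|=1+\sum_t|w_t|$, which bounds the number of prefixes of the words, including the empty one.

For $\lambda$ the reciprocal of a positive integer, let $N(\T,\lambda)$ be the least size of a system in which less than a $\lambda$-fraction of the elements fail, or $\infty$ if there is none. The pair $(\T,\lambda)$ is \emph{admissible} if either $N(\T,\lambda)=\infty$, or there is a system in which every element passes. The next lemma combines infinitely many tests into one local cost.

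\begin{lemma}\label{lem:sum}
Fix $k$. Let $(\T_i,\lambda_i)$, $i\ge1$, be admissible pairs on $k$-systems, put $N_i=N(\T_i,\lambda_i)$, and let $z_1<z_2<\cdots$ be positive integers. Suppose that an algorithm, given $i$, writes down $z_i$, $\T_i$ and $1/\lambda_i$ (in unary) in time $2^{O(z_i)}$. Then there are positive integers $c,\kappa$ and a local cost $f$ such that
$$
\mu_f=1-\frac1\kappa\sum_{i:\,N_i<\infty}2^{-cz_i}\qquad\text{and}\qquad
\mu_f(N)-\mu_f\ge\frac1\kappa\sum_{i:\,N<N_i<\infty}2^{-cz_i}\quad\text{for all }N.
$$
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:labels} we may use labels. Our permutations are $\sigma_1,\dots,\sigma_k,\nu,\delta,\pi,\rho,\tau$, and \emph{letter} will refer only to the $\sigma_l^{\pm1}$. The root symbols are $\langle$, $\langle^*$ and $[\,$. A \emph{name} is a string $\langle\ta^j\rangle$ with $j\ge0$, or $[\tb^i]$ with $i\ge1$. A strip has a given name if its text begins with it, ignoring the star. Every symbol of a name also has a barred version, which is not a root symbol.

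Put $B_i=|\T_i|/\lambda_i$. With $c$ to be chosen below, let $\LL$ consist of the following strings.
\begin{itemize}
\item[(S1)] $\langle\,\rangle$, and $\langle\ta^j\rangle\ \overline{\langle\ta^{j-1}\rangle}\ \overline{\langle\ta^{j-1}\rangle}$ for $j\ge1$.
\item[(S2)] $\langle^*\ta^j\rangle\ \overline{\langle\ta^{j-1}\rangle}\ \overline{\langle\ta^{j-1}\rangle}$ followed by $B_i$ copies of $\overline{[\tb^i]}$, where $j=cz_i$.
\item[(S3)] $[\tb^i]\,w_1\varepsilon_1\cdots w_p\varepsilon_p$, where $w_1,\dots,w_p$ are the words of $\T_i$ and $\varepsilon_1,\dots,\varepsilon_p\in\{+,-\}$ are answers accepted by its circuit.
\end{itemize}
The symbols in (S3) are \emph{test symbols}. There is a constant $c_0$, independent of $c$, with the following properties. A one-tape machine for $\LL$ accepts the strings (S1) in time $O((j+1)^{c_0})$ and the strings (S2), (S3) in time $O(2^{c_0z_i})$, and $B_i=O(2^{c_0z_i})$. Only the implied constants depend on $c$. Take $c=3c_0+1$.

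With $\kappa$ to be chosen below, we impose these rules on every element $x$.
\begin{itemize}
\item[(R1)] The rule of Lemma~\ref{lem:strip} for $\LL$.
\item[(R2)] If $x$ has a barred symbol, then $x\pi$ has its unbarred version, ignoring stars. If moreover this is not a closing bracket, then $x\nu\pi=x\pi\nu$.
\item[(R3)] If $x$ is the root of a strip named $\langle\,\rangle$, then none of $x\rho,\dots,x\rho^{\kappa-1}$ is such a root.
\item[(R4)] If $x$ has a test symbol and $g$ is a letter, then $xg$ has the same symbol, up to exchanging $+$ and $-$. If moreover $x\nu$ has a test symbol and is not a root, then $x\nu g=xg\nu$.
\item[(R5)] If the symbol of $x$ is a letter $g$, then $x\tau=x\nu^{-1}\tau\nu g$ when the symbol of $x\nu^{-1}$ is a letter, and $x\tau=xg$ otherwise. If the symbol of $x$ is $+$ or $-$, then it is $+$ exactly when $\tau$ fixes $x\nu^{-1}$.
\end{itemize}
Define
$$
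f(X,x)=1-\mathbf 1[x\text{ has the symbol }\langle^*\,]+2\cdot\mathbf 1[x\text{ violates a rule}].
$$

We first bound $f(X)$ from below. Call a strip \emph{clean} if all its elements obey the rules, and let $u$ be the number of unclean strips. Let $x_j$ and $v_j$ be the numbers of clean and unclean strips named $\langle\ta^j\rangle$. Let $Y_i$ be the set of strips named $[\tb^i]$, and let $u_i$ of them be unclean.

By (R2), $\pi$ maps each barred name in a clean text onto the beginning of a strip with that name. Different occurrences give different strips. Hence $2x_j\le x_{j-1}+v_{j-1}$. By (R3), the sets $\{x,x\rho,\dots,x\rho^{\kappa-1}\}$, for $x$ the root of a clean strip named $\langle\,\rangle$, are disjoint and have size $\kappa$. So $x_0\le|X|/\kappa$, and therefore
\begin{equation}\label{eq:tree}
x_j\le2^{-j}|X|/\kappa+\sum_{l<j}2^{l-j}v_l.
\end{equation}

The action of $\sigma_1,\dots,\sigma_k$ on roots gives partial injections of $Y_i$. Extend them so that $Y_i$, if non-empty, becomes a $k$-system. By (R4), if $C\in Y_i$ is clean, then each letter $g$ maps the $a$-th element of $C$ to the $a$-th element of $Cg$, for every position $a$ of the text.

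Suppose that $Cw$ is clean for every prefix $w$ of a word of $\T_i$. If such a prefix $w$ ends at position $a$ of the text, then $\tau$ maps the $a$-th element of $C$ to the $a$-th element of $Cw$; this follows from (R5) by induction on $|w|$. So the answers in the text of $C$ are the true ones, and $C$ passes $\T_i$. Each prefix permutes $Y_i$, so at most $|\T_i|u_i$ elements of $Y_i$ fail.

If $|X|<N_i$, it follows that $\lambda_i|Y_i|\le|\T_i|u_i$, that is, $|Y_i|\le B_iu_i$. Each clean starred strip with $j=cz_i$ points to $B_i$ members of $Y_i$ of its own, so there are at most $u_i$ such strips. For the other indices $i$ we use \eqref{eq:tree}. In total, the number of starred roots is at most
$$
\frac{|X|}\kappa\sum_{i:\,N_i\le|X|}2^{-cz_i}+\sum_lv_l+\sum_iu_i+u\ \le\ \frac{|X|}\kappa\sum_{i:\,N_i\le|X|}2^{-cz_i}+2u.
$$
At least $u$ elements violate a rule, and so
\begin{equation}\label{eq:sound}
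\mu_f(N)\ge1-\frac1\kappa\sum_{i:\,N_i\le N}2^{-cz_i}.
\end{equation}

For the converse, let $\mathcal I$ be a finite non-empty set of indices with $N_i<\infty$. (If there is no such index, one filler gives $\mu_f\le1$.) For $i\in\mathcal I$ fix a system $X_i$ in which every element passes $\T_i$. Choose $x_0$ divisible by $2^{cz_i}|X_i|$ for all $i\in\mathcal I$.

Using Lemma~\ref{lem:strip}(ii), take $2^{-j}x_0$ strips named $\langle\ta^j\rangle$ for each $0\le j\le\max_{i\in\mathcal I}cz_i$. These are of type (S2) if $j=cz_i$ with $i\in\mathcal I$, and of type (S1) otherwise. For $i\in\mathcal I$ take also $B_i2^{-cz_i}x_0$ strips of type (S3). Identify them with the elements of disjoint copies of $X_i$, and let each carry the true answers for its element. The total number of elements is at most
$$
x_0\cdot O\Bigl(\sum_{j\ge0}2^{-j}(j+1)^{2c_0}+\sum_{i\ge1}2^{(3c_0-c)z_i}\Bigr)\le\kappa x_0,
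$$
where $\kappa$ is a constant independent of $\mathcal I$. This is our choice of $\kappa$; note that $\LL$ does not depend on it.

Add fillers, fixed by $\nu$ and $\delta$, to get exactly $\kappa x_0$ elements. Let $\rho$ consist of cycles of length $\kappa$, each through one root of a strip named $\langle\,\rangle$. Let $\pi$ map the barred names onto the names of distinct strips. On the texts of type (S3), define the $\sigma_l$ and $\tau$ by the descriptions in the first half of the proof. All these maps are injective, so they extend to permutations, and no rule is violated. The average cost is $1-\kappa^{-1}\sum_{i\in\mathcal I}2^{-cz_i}$. Together with \eqref{eq:sound} this proves the lemma.
\end{proof}

We will use the following consequence of Theorem~\ref{thm:transfer}:
\begin{equation}\label{eq:error}
\wsat(n,H)-C_Hn^{s-1}\ \ge\ \frac{\mu_f(n^{s-1})-\mu_f}{q\,(s-1)!}\,n^{s-1}-O(n^{s-2}).
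\end{equation}
In a $3$-system, call an element \emph{marked} if $\sigma_3$ fixes it. A test can ask whether $xw$ is marked, using the word $w\sigma_3w^{-1}$. As in Lemma~\ref{lem:labels}, any marking can be realized after doubling the system.

For Theorem~\ref{thm:elem} we need short tests that only huge systems can pass. We get them by forcing many independent bits; compare Slofstra~\cite{Slo} for a similar effect in groups.

\begin{proof}[Proof of Theorem~\ref{thm:elem}]
Let $z_i=2^i$, $m_i=2^{z_i}$ and $\lambda_i=1/2$. Let $\beta_l(x)\in\{0,1\}$ indicate whether $x\sigma_1^l$ is marked. An element $x$ passes $\T_i$ if
$$
\beta_0(x\sigma_2)\ne\beta_0(x)\qquad\text{and}\qquad\beta_l(x\sigma_2)=\beta_l(x)\quad\text{for }1\le l<m_i.
$$
This test can be written down in time polynomial in $m_i$. Every element passes in the system on $\{0,1\}^{\mathbb Z_{m_i}}$ in which $\sigma_1$ rotates the coordinates, $\sigma_2$ flips coordinate $0$, and coordinate $0$ gives the marking. So the pair is admissible and $N_i<\infty$.

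Suppose that more than half of the elements of $X$ pass, and choose $x\in X$ uniformly at random. Fix a value of $(\beta_1,\dots,\beta_{m_i-1})$, and let $n_0$ and $n_1$ count the elements with this value that have $\beta_0=0$ and $\beta_0=1$, respectively. Since $\sigma_2$ is injective, at most $2\min(n_0,n_1)$ of these elements pass. The binary entropy of $p$ is at least $2\min(p,1-p)$. Hence the conditional entropy of $\beta_0$ given $\beta_1,\dots,\beta_{m_i-1}$ is at least $1/2$. The sequence $(\beta_l)$ is stationary, so by the chain rule $(\beta_0,\dots,\beta_{m_i-1})$ has entropy at least $m_i/2$. Thus $N_i\ge2^{m_i/2}$.

Apply Lemma~\ref{lem:sum} and then Theorem~\ref{thm:transfer}. The number $\sum_i(2^c)^{-2^i}$ is transcendental, by Kempner's theorem~\cite{Kem} that $\sum_ig^{-2^i}$ is transcendental for every integer $g\ge2$. Hence so are $\mu_f$ and $C_H$. For large $N$ let $i$ be least with $m_i>2\log_2N$. Then $N<N_i<\infty$ and $m_i=m_{i-1}^2\le(2\log_2N)^2$, so
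$$
\mu_f(N)-\mu_f\ge\kappa^{-1}(2\log_2N)^{-2c}.
$$
By \eqref{eq:error} the theorem holds with $a=2c+1$.
\end{proof}

For Theorem~\ref{thm:main} we need the following result, proved in~\cite[Section 7]{BCLV} from the main theorem of~\cite{BCV}, which builds on~\cite{JNVWY}.

\begin{theorem}[Bowen, Chapman, Lubotzky and Vidick]\label{thm:BCLV}
There is an algorithm which, given a Turing machine $\mathcal M$, outputs an integer $k$, a test $\T$ on $k$-systems and a rational $\lambda>0$ such that the following holds. If $\mathcal M$ halts, then in some $k$-system every element passes $\T$. If $\mathcal M$ does not halt, then in every $k$-system at least a $\lambda$-fraction of the elements fail $\T$.
\end{theorem}

In the language of~\cite{BCLV}, the output is a \emph{subgroup test}, which is a finite probability distribution on tests in our sense. It has a perfect finitely described strategy if $\mathcal M$ halts, and sofic value at most $1-\lambda$ otherwise, for an explicit $\lambda=\lambda(\mathcal M)$. The form above follows by taking the conjunction of the tests in its support.

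\begin{lemma}\label{lem:three}
In Theorem~\ref{thm:BCLV} we may assume that $k=3$ and that $1/\lambda$ is an integer.
\end{lemma}
\begin{proof}
Decreasing $\lambda$ makes $1/\lambda$ an integer. In a $3$-system put $g_l=\sigma_1^l\sigma_2\sigma_1^{-l}$ for $l\in[k]$. Let $x$ pass $\T'$ if two conditions hold. First, one of $x,x\sigma_1,\dots,x\sigma_1^{k-1}$ is marked. Second, if $x$ is marked, then so are all $xg_l^{\pm1}$, and $x$ passes $\T$ with respect to $g_1,\dots,g_k$.

Suppose that every element of a $k$-system $X$ passes $\T$. On $X\times\mathbb Z_k$ let $\sigma_1$ increase the second coordinate, let $\sigma_2$ act on layer $l$ as the $l$-th permutation of $X$, and mark layer $0$. Then every element passes $\T'$.

Conversely, suppose that an $\varepsilon$-fraction of a $3$-system $X$ fails $\T'$, where $\varepsilon<\lambda':=\lambda/(2k|\T|)$. The set $Y$ of marked elements has size at least $|X|/(2k)$. Restrict the $g_l$ to partial injections of $Y$ and extend these to permutations. An element $y\in Y$ passes $\T$ in this system if $yw$, computed in $X$, passes $\T'$ for every prefix $w$ of a word of $\T$. So at most $|\T|\varepsilon|X|<\lambda|Y|$ elements of $Y$ fail, and $\mathcal M$ halts. Thus $(\T',\lambda')$ is as required.
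\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a computable bijection $(e,t)\mapsto i(e,t)$ from pairs of positive integers to positive integers. Let $\mathcal M_{i(e,t)}$ be the machine that runs the $e$-th program on input $(e,t)$. Let $(\T_i,\lambda_i)$ be the pair obtained from $\mathcal M_i$ by Lemma~\ref{lem:three}. It is admissible, and $N_i<\infty$ exactly when $\mathcal M_i$ halts. Let $z_i$ be $i$ plus the number of steps needed to write down the first $i$ pairs, with the $1/\lambda_j$ in unary. Lemma~\ref{lem:sum} now gives $c,\kappa,f$, and Theorem~\ref{thm:transfer} gives $H$.

The binary digit of $\kappa(1-\mu_f)$ in position $cz_i$ tells whether $\mathcal M_i$ halts. A computable real has a computable binary expansion, so neither $\mu_f$ nor $C_H$ is computable.

Next, let $\psi:\mathbb N\to\mathbb N$ be computable, non-decreasing and unbounded. We claim that
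\begin{equation}\label{eq:slow}
\mu_f(N)-\mu_f\ge1/\psi(N)\qquad\text{for all large }N.
\end{equation}
Let $n(e,t)$ be the least $N$ with $\psi(N)\ge\kappa2^{cz_{i(e,t+1)}}$. Consider the program which, on input $(e,t)$, checks by exhaustive search whether $N_{i(e,t)}\le n(e,t)$. It loops forever if so, and halts if not. From now on let $e$ be the index of this program. If $N_{i(e,t)}\le n(e,t)$, then $\mathcal M_{i(e,t)}$ does not halt, and so $N_{i(e,t)}=\infty$, which is absurd. Hence the program always halts, and
$$
n(e,t)<N_{i(e,t)}<\infty\qquad\text{for all }t.
$$
Since $n(e,t)\to\infty$ as $t\to\infty$, for each $N\ge n(e,1)$ there is $t\ge2$ with $n(e,t-1)\le N<n(e,t)$. For $i=i(e,t)$ we then have $N<N_i<\infty$ and $\psi(N)\ge\kappa2^{cz_i}$. So \eqref{eq:slow} follows from Lemma~\ref{lem:sum}.

Finally, given $\omega$, apply \eqref{eq:slow} with $\psi(N)=\bigl\lceil\sqrt{\min(\omega(n),n)}\,\bigr\rceil$, where $n=\lfloor N^{1/(s-1)}\rfloor$. Both $1/\omega(n)$ and $1/n$ are $o(1/\psi(n^{s-1}))$. Hence \eqref{eq:error} gives $\wsat(n,H)-C_Hn^{s-1}\ge n^{s-1}/\omega(n)$ for all large $n$.
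\end{proof}

\end{document}
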